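\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Artin groups of large type have the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} We show that every Artin group of large type has a normal subgroup, with virtually abelian quotient, which is an increasing union of hyperbolic, virtually compact special groups. The defining graph is arbitrary, and may contain Euclidean triangles. It follows that all Artin groups of large type have the Haagerup property and are weakly amenable with constant $1$.
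\end{minipage}
\end{center}

\section*{Introduction}

Let $\Gamma$ be a finite simple graph with vertex set $S$, in which each edge $\{s,t\}$ has an integer label $m_{st}\geq 2$. The Artin group $A=A(\Gamma)$ is generated by $S$, with one relation
$$\underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}$$
for each edge. Its quotient by the squares of the generators is the Coxeter group $W$. The group $A$ is of \emph{large type} if no label equals $2$. In this case, a triangle of $\Gamma$ is called \emph{Euclidean} if its three labels equal $3$.

\medskip

Not all Artin groups are CAT(0), according to the recent preprint~\cite{Ope}. Those of large type nevertheless have many features of nonpositive curvature. They are systolic (see~\cite{HO}) and exact (see~\cite{BCGO}), and they are hierarchically hyperbolic when $\Gamma$ has no Euclidean triangle (see~\cite{HMS}).

\medskip

Cubulating Artin groups, a problem raised by Haglund and Wise (see~\cite{HW}), is harder. Cocompact cubulations are rare (see~\cite{HJP} and \cite{Hae1}), and Wu and Ye have shown that pure braid groups are not virtually special in general (see~\cite{WY}). The work closest to this article is that of Haettel~\cite{Hae2}. He constructed proper actions on finite-dimensional CAT(0) cube complexes when $\Gamma$ is a forest, when $\Gamma$ is bipartite without label $2$, and when $\Gamma$ has neither triangles nor label $3$. He deduced the Haagerup property and weak amenability for these groups. His gluing construction requires $\Gamma$ to have no triangle.

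We obtain these two properties for all Artin groups of large type. To do so, we cubulate the finitely generated subgroups of a normal subgroup with amenable quotient.

\begin{mthm}\label{thm:main}
Let $A$ be an Artin group of large type. There is a normal subgroup $A_0$ of $A$ such that $A/A_0$ is virtually abelian, and $A_0$ is an increasing union of hyperbolic, virtually compact special groups.
\end{mthm}

\begin{mcor}\label{cor:main}
Let $A$ be an Artin group of large type.
\begin{enumerate}
\item The group $A$ has the Haagerup property. Equivalently, it has a metrically proper isometric action on a median space.
\item The group $A$ is weakly amenable, and its Cowling--Haagerup constant is $1$.
\item The group $A$ is $K$-amenable, and the Baum--Connes conjecture with coefficients holds for $A$.
\end{enumerate}
\end{mcor}

Recall that a countable group has the Haagerup property if the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity (see~\cite{CCJJV}). It is weakly amenable with constant $1$ if the function $1$ is a pointwise limit of finitely supported functions of Herz--Schur norm at most $1$. By the first item, the cubulation problem has a positive answer in large type when CAT(0) cube complexes are replaced by median spaces.

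The Artin group of a single Euclidean triangle is already virtually a mapping class group, so the corollary contains the following case.

\begin{mcor}\label{cor:braid}
The conclusions of Corollary~\ref{cor:main} hold for the mapping class group of the five-punctured sphere, for the braid group $B_4$ and for $\mathrm{Aut}(F_2)$.
\end{mcor}

We do not obtain a proper cubical action of $A$ itself. The proof also uses the absence of the label $2$ in an essential way, and it does not decide the Haagerup property for general Artin groups.

\medskip

Here is the strategy. Each edge of the Cayley complex of $A$ carries a root of $W$. Counting these roots modulo a suitable integer gives a height function with values in a free abelian group of finite rank. A \emph{region} is a component of the part of the complex where the height lies in a given box. We prove that stabilizers of regions with finite boxes are virtually special, by cutting the box repeatedly and applying Wise's quasiconvex hierarchy theorem. Splittings of certain $2$-dimensional Artin groups along free groups were used earlier by Jankiewicz to prove residual finiteness (see~\cite{Jan}). Our splittings are along different subgroups.

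\medskip

The first difficulty is to show that the walls along which we cut are trees. For each wall, we use an ordering of the roots to assign angles in a version of the Deligne complex. These angles are nonpositively curved, and they make the given wall convex.

\medskip

The main difficulty is quasiconvexity. For a Euclidean triangle, wall stabilizers come from fibers of a Birman exact sequence, and are exponentially distorted in $A$. We show that this distortion disappears in a region with a finite box. In a disc diagram, a certain kind of U-turn along a wall either meets curvature or produces another U-turn along a parallel wall, half a step further in a Euclidean plane. The box stops this drift after a bounded number of steps. Hence walls are at most polynomially distorted, which in a hyperbolic group implies quasiconvexity.

\medskip

\textbf{Outline of the article:} Section~\ref{sec:height} introduces the height function and the regions, and Section~\ref{sec:dihedral} treats dihedral groups. Section~\ref{sec:complex} describes the square complex in which we draw diagrams. We prove that walls are trees in Section~\ref{sec:walls}, and that stabilizers of regions are hyperbolic in Section~\ref{sec:hyp}. Section~\ref{sec:caps} contains the distortion estimate. Theorem~\ref{thm:main} is proved in Section~\ref{sec:hierarchy}, and the corollaries in Section~\ref{sec:cor}.

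\section{The height function}\label{sec:height}

From now on, $A$ is of large type. We write $\bar g\in W$ for the image of $g\in A$, and $A_T$, $W_T$ for the subgroups generated by $T\subset S$. The group $W$ acts on $V=\bigoplus_{s\in S}\R\alpha_s$ by its geometric representation (see~\cite{Hum}). It preserves the symmetric form $B$ given by $B(\alpha_s,\alpha_s)=1$ and
\begin{equation}\label{eq:large}
B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})\leq -1/2 \qquad (s\neq t),
\end{equation}
where $m_{st}=\infty$ if $\{s,t\}$ is not an edge. Two reflections are \emph{parallel} if their product has infinite order.

\begin{lem}\label{lem:parallel}
Let $\{s,t,x\}$ be a triangle of $\Gamma$. Every reflection of $W_{st}$ other than $s$ and $t$ is parallel to $x$.
\end{lem}

\begin{proof}
Its positive root is $a\alpha_s+b\alpha_t$, where $a$ and $b$ have the form $\sin(k\pi/m_{st})/\sin(\pi/m_{st})$ with $0<k<m_{st}$. Thus $a,b\geq1$, and $B(a\alpha_s+b\alpha_t,\alpha_x)\leq-1$.
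\end{proof}

Let $\Sigma$ be the unoriented Cayley graph of $W$. Its edge $\{w,ws\}$ \emph{carries} the reflection $wsw^{-1}$. If $m=m_{st}$ is finite, each coset of $W_{st}$ spans a cycle of length $2m$, which we call a \emph{polygon}. A polygon carries $m$ reflections, each on two opposite edges. No two of them are parallel.

Let $X$ be the Cayley $2$-complex of $A$. The oriented edge from $g$ to $gs$ has \emph{root} $\bar g\alpha_s$, and it is an \emph{$r$-edge} for $r=\bar gs\bar g^{-1}$. The boundary of a $2$-cell projects onto a polygon. It consists of two positive paths starting at some vertex $g$, the \emph{source} of the cell. Both paths read the images under $\bar g$ of the positive roots of $W_{st}$, in opposite orders. In particular, opposite edges of a $2$-cell have the same root. Join the midpoints of opposite edges by an arc, in every $2$-cell. The components of the resulting abstract graph are the \emph{walls} of $X$.

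Let $\mathcal O$ be the ring generated by the algebraic integers $2\cos(\pi/m_{st})$. Then $L=\bigoplus\mathcal O\alpha_s$ is a $W$-invariant free abelian group of finite rank. Fix an integer $p\geq 1$ such that, for each edge $\{s,t\}$ of $\Gamma$, the $2m_{st}$ roots of $W_{st}$ are distinct modulo $pL$. The \emph{colour} of an edge of $X$ is the class of its root in the finite set $C=L/pL$. Two distinct edges of a $2$-cell have the same colour if and only if they are opposite.

Define $h:A\to\Z^C$ by letting $h(g)$ count, with signs, the edges of each colour on a path from $1$ to $g$. This does not depend on the path. It is a reduction of the classical cocycle counting roots, which goes back to Tits~\cite{Tit}. We have
$$h(gg')=h(g)+\bar g\cdot h(g'),$$
so $h$ defines a homomorphism $A\to\Z^C\rtimes\mathrm{Sym}(C)$. Let $A_0$ be its kernel. Then $A/A_0$ is virtually abelian, and each fiber of $h$ is a finite union of $A_0$-orbits.

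\begin{defi}
A \emph{box} is a product of intervals in $\Z^C$. A \emph{region} is a component of the subcomplex of $X$ formed by the cells whose vertices all have height in a given box. The region is \emph{bounded} if the box is finite. We write $G_Y$ for the stabilizer of a region $Y$ in $A_0$.
\end{defi}

The complex $X$ is a region. If $Y$ is bounded, then $G_Y$ acts freely and cocompactly on $Y$. Let $Y_k$ be the region containing $1$ for the box $[-k,k]^C$. Every finite path starting at $1$ lies in some $Y_k$, so
\begin{equation}\label{eq:union}
A_0\text{ is the increasing union of the groups }G_{Y_k}=A_0\cap Y_k.
\end{equation}

\begin{lem}\label{lem:bounded}
For each bounded region $Y$, there is a constant $N$ such that the following hold.
\begin{enumerate}
\item If $s\in S$ and $g,gs^k\in Y$, then $|k|\leq N$.
\item If $T$ is a Euclidean triangle, $u\in A_T$ and $g,gu\in Y$, then $\bar u$ has length at most $N$ in $W_T$.
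\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be the $\ell^1$-diameter of the box. If $g,gu\in Y$, then $\|h(u)\|_1\leq N$. The coordinates of $h(s^k)$ add up to $k$, which gives the first item.

Let $T=\{s,t,x\}$ be Euclidean, and put $\delta=\alpha_s+\alpha_t+\alpha_x$. The roots of $W_T$ are the vectors $\beta+k\delta$, where $k\in\Z$ and $\beta$ is one of the six roots of $W_{st}$. The colour of such a root determines $k$ modulo $p$, and hence determines $\beta$. In the tiling of the plane associated with $W_T$, the root $\beta$ records which of the three families of mirrors an edge crosses, and in which direction. So the number of mirrors of each family separating $1$ from $\bar u$ is a signed sum of coordinates of $h(u)$. The three families involve disjoint sets of coordinates. Hence the length of $\bar u$ is at most $\|h(u)\|_1$.
\end{proof}

\section{The dihedral case}\label{sec:dihedral}

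Fix an edge $\{s,t\}$ of $\Gamma$, with label $m$. By van der Lek's theorem~\cite{vdL}, $A_{st}$ is the dihedral Artin group, so its Cayley complex $X_{st}$ embeds in $X$.

\begin{lem}\label{lem:dihedral}
The following hold.
\begin{enumerate}
\item The walls of $X_{st}$ are trees.
\item There is a constant $\mu$ with the following property. If an immersed edge path in $X_{st}$ has no $r$-edge, for some reflection $r\in W_{st}$, then its length is at most $\mu$ times the distance in $X_{st}$ between its endpoints.
\item The group $A_{st}\cap A_0$ is free and has trivial image in $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be the kernel of $A_{st}\to W_{st}$, and let $M=P\backslash X_{st}$. The $1$-skeleton of $M$ is a polygon with doubled edges, and each vertex is the source of one $2$-cell. Fix a reflection $r$ of $W_{st}$. Removing the open $r$-edges and the open $2$-cells leaves two graphs $M_+$ and $M_-$. The graph $M_+$ has vertices $u_0,\dots,u_{m-1}$, edges $a_i$ from $u_{i-1}$ to $u_i$, and edges $b_i$ from $u_i$ to $u_{i-1}$.

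The $m$ cells with source in $M_+$ all contain the two edges going from $M_+$ to $M_-$. Together they form a product $\Theta_+\times[0,1]$ attached to $M_+$ and $M_-$, where the graph $\Theta_+$ has two vertices joined by $m$ edges. The attaching map $\Theta_+\to M_+$ sends these edges to the paths
$$p_k=b_1^{-1}\cdots b_k^{-1}a_{k+1}\cdots a_{m-1},\qquad 0\leq k\leq m-1.$$
The loops $p_{k-1}p_k^{-1}$ form the basis of $\pi_1(M_+)$ given by the spanning tree $\bigcup b_i$. So this map is a homotopy equivalence. Reversing the orientations, so is $\Theta_+\to M_-$. The cells with source in $M_-$ form a second product $\Theta_-\times[0,1]$ with the same properties.

Thus $M$ is a graph of spaces over a circle, whose four attaching maps are homotopy equivalences. It follows that $P=F\rtimes\Z$, where $F=\pi_1(M_\pm)=\pi_1(\Theta_\pm)$ is free, and the projection to $\Z$ is half the signed number of $r$-edges. The central element $(st)^m$ maps to $1\in\Z$, so $P=F\times\Z$.

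The walls dual to $r$-edges are therefore universal covers of $\Theta_\pm$, which proves the first item. Likewise, the components of the preimage of $M_\pm$ are trees. They are uniformly quasi-isometrically embedded, because $F$ is a retract of the finite index subgroup $P$. This gives the second item. Finally, suppose that $g\in A_{st}$ and $h(g)=0$. For every $r$, a path from $1$ to $g$ in $X_{st}$ has signed number of $r$-edges zero. Hence $\bar g=1$ and $g\in F$.
\end{proof}

\section{The square complex}\label{sec:complex}

Let $Y$ be a region. We call its vertices \emph{chambers}. For $s\in S$, a \emph{panel} of type $s$ is a component of the graph formed by all the chambers and the edges of $Y$ labeled $s$. For an edge $\{s,t\}$ of $\Gamma$, a \emph{block} of type $\{s,t\}$ is defined in the same way, using the edges labeled $s$ or $t$. The \emph{label} of this block is $m_{st}$.

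Chambers, panels and blocks project to vertices, edges and polygons of $\Sigma$, respectively, and we say that they carry the corresponding reflections. An \emph{$r$-panel} is a panel carrying $r$.

Let $K(Y)$ be the square complex whose vertices are the chambers, panels and blocks, taken with their types. Edges join each panel of type $s$ to the chambers that it contains, and to the blocks of types $\{s,t\}$ containing it. For each chamber $g$ and each edge $\{s,t\}$ of $\Gamma$, there is a square $(g;s,t)$. Its vertices are, in cyclic order, $g$, its panel of type $s$, its block of type $\{s,t\}$ and its panel of type $t$. For $Y=X$, this is the modified Deligne complex of Charney and Davis~\cite{CD}.

\begin{lem}\label{lem:Ksc}
If $Y$ is simply connected, then so is $K(Y)$.
\end{lem}

\begin{proof}
Send each edge of $Y$ to the path of length $2$ through its panel. This map extends to $Y$, since the boundary of each $2$-cell is sent into the star of a block. Links of blocks are connected, so every loop of $K(Y)$ can be pushed off the blocks. Hence $\pi_1(Y)\to\pi_1(K(Y))$ is onto.
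\end{proof}

A \emph{disc} is a square complex $D$ homeomorphic to the closed $2$-disc, with a combinatorial map to $K(Y)$ that induces immersions on links. If $K(Y)$ is simply connected, every embedded cycle bounds a disc, namely a van Kampen diagram of minimal area. Vertices of $D$ inherit the names and attributes of their images. The \emph{degree} $d(v)$ is the number of squares of $D$ at $v$. The inequality $d(v)\geq 2m$ in the next lemma is due to Appel and Schupp~\cite{AS}.

\begin{lem}\label{lem:degrees}
In a disc, interior chambers have degree at least $3$, and interior panels have degree at least $4$. Let $v$ be an interior block with label $m$. For each reflection $r$ carried by $v$, at least two edges join $v$ to $r$-panels. In particular $d(v)\geq2m$.
\end{lem}

\begin{proof}
In $K(Y)$, the link of a chamber is $\Gamma$, and the link of a panel is a simple bipartite graph. Around $v$, consecutive chambers differ by nonzero powers of two generators, which alternate. This gives a nontrivial immersed closed path in a translate of some $X_{st}$. By Lemma~\ref{lem:dihedral}(2), it contains an $r$-edge. Its signed number of $r$-edges is zero, so at least two of the powers consist of $r$-edges.
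\end{proof}

An interior chamber of degree $3$ will be called a \emph{triangle}. Its link maps onto a triangle $T$ of $\Gamma$, which is its \emph{type}. Its three panels are its \emph{sides}, and its three blocks are its \emph{corners}. We will often use the following observation:
\begin{quote}
$(*)$ If two triangles share a side which is interior of degree $4$, then they share the two corners adjacent to this side. Hence they have the same type $T$, and lie in the same coset of $A_T$.
\end{quote}
When $T$ is Euclidean, we view the corresponding coset of $W_T$ as the tiling of the plane by unit equilateral triangles. Then triangles, sides and corners project to tiles, edges and vertices. By Lemma~\ref{lem:bounded}(2), if $Y$ is bounded, the triangles lying in one coset of $A_T$ project to a set of uniformly bounded diameter.

Suppose that each square is given an angle $\theta\in[0,\pi]$ at its block, which may depend on the square. Give it the angle $\pi-\theta$ at its chamber, and $\pi/2$ at its two panels. Let $\angle(v)$ be the total angle at $v\in D$. The curvature is $\kappa(v)=2\pi-\angle(v)$ in the interior and $\kappa(v)=\pi-\angle(v)$ on the boundary. The combinatorial Gauss--Bonnet formula reads
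\begin{equation}\label{eq:GB}
\sum_{v\in D}\kappa(v)=2\pi.
\end{equation}

\section{The walls}\label{sec:walls}

Fix a reflection $r$, and a root $\beta$ of $r$. Order $V$ lexicographically, using linear coordinates of which the first is $B(\beta,\cdot)$. The square $(g;s,t)$ is \emph{thin} if $\bar g\alpha_s$ and $\bar g\alpha_t$ have the same sign for this order, and \emph{thick} otherwise. The \emph{$r$-angles} are given by $\theta=0$ for thin squares and $\theta=\pi/2$ for thick squares.

\begin{lem}\label{lem:angles}
The $r$-angles have the following properties.
\begin{enumerate}
\item Let $g$ be a chamber in an $r$-panel. The squares at $g$ containing this panel are thick, and all the other squares at $g$ are thin.
\item For each block, there are two opposite vertices of its polygon such that a square at this block is thin exactly when its chamber projects to one of them.
\item In a disc, an interior block has at least four thick squares. It has at least five if its label is at least $4$.
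\item Every interior vertex of a disc has $\kappa\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\bar g\alpha_s=\pm\beta$, then by~\eqref{eq:large} every root $\bar g\alpha_t$ with $t\neq s$ has the sign opposite to that of $\bar g\alpha_s$. This proves (1).

The order selects a positive system in the dihedral root system of a polygon. Exactly one vertex $w$ of the polygon has $w\alpha_s$ and $w\alpha_t$ both positive, and only the opposite vertex has both negative. This proves (2).

The edges at these two vertices carry only two of the $m$ reflections. Consider an interior block, and the vertices of its link in the disc that correspond to the other $m-2$ reflections. There are at least $2(m-2)$ of them by Lemma~\ref{lem:degrees}, and the squares on both sides of each are thick. If $m=3$, they are pairwise nonadjacent, which gives four thick squares. If $m\geq4$, they form a proper subset of a cycle with at least four elements, which gives five. This proves (3).

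Statement (4) follows for blocks, and it holds for panels by Lemma~\ref{lem:degrees}. Every angle at a chamber is at least $\pi/2$, so it remains to consider triangles. Two of any three roots have the same sign, so a triangle has a thin square, which contributes $\pi$.
\end{proof}

If $Z$ is $K(Y)$ or a disc, let $Z_r$ be the subgraph formed by the $r$-panels and the edges joining them to blocks. An \emph{$r$-path} is an immersed path in $Z_r$.

\begin{lem}\label{lem:forest}
For every disc $D$, the graph $D_r$ is a forest whose leaves lie on $\partial D$. If $Y$ is simply connected, then $K(Y)_r$ is a forest.
\end{lem}

\begin{proof}
In either case, an embedded cycle would give a disc $D'$ with $\partial D'\subset D'_r$. Each boundary vertex of $D'$ has degree at least $2$, since a square has one block and at most one $r$-panel. The first and last squares at a boundary block are thick. So $\kappa\leq0$ everywhere in $D'$, contradicting~\eqref{eq:GB}. The statement on leaves follows from Lemma~\ref{lem:degrees}.
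\end{proof}

\begin{pro}\label{pro:walls}
The walls of $X$ are trees, and every region is simply connected.
\end{pro}

\begin{proof}
All the edges dual to a wall have the same root, hence the same reflection $r$ and the same colour $c$. The coordinate $h_c$ takes the same value at their initial vertices, as one checks in each $2$-cell. Along a panel, $h_c$ is nondecreasing, and it increases on each edge of colour $c$. So a panel contains at most one edge dual to the wall.

An embedded cycle of the wall thus gives a closed path in the forest $K(X)_r$ that visits each panel at most once. This path must leave each panel through the edge by which it entered, so it visits only one block. This contradicts Lemma~\ref{lem:dihedral}(1).

Now let $Y$ be a simply connected region. Its walls, that is, the components of the intersections of walls with $Y$, are trees. Fix a colour $c$ and an integer $k$, and consider the walls of $Y$ dual to the edges going from $h_c=k$ to $h_c=k+1$. Each $2$-cell contains at most one of their arcs, so they are embedded, two-sided and disjoint. They decompose $Y$ as a graph of spaces with simply connected edge spaces. Hence the underlying graph is a tree, and the vertex spaces are simply connected. Each vertex space deformation retracts onto a region for one of the two boxes obtained by imposing $h_c\leq k$ or $h_c\geq k+1$. Every region is obtained from $X$ by finitely many such cuts.
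\end{proof}

\section{Hyperbolicity}\label{sec:hyp}

Until the end of Section~\ref{sec:hierarchy}, $Y$ is a bounded region, $K=K(Y)$ and $G=G_Y$. Constants may depend on $Y$. The stabilizer in $G$ of a panel is trivial, since the elements of $A_0$ have exponent sum zero. The stabilizer of a block acts cocompactly on that block. By Lemma~\ref{lem:dihedral}(3), it is a finitely generated free group with trivial image in $W$.

\begin{pro}\label{pro:hyp}
The group $G$ is hyperbolic, and blocks are uniformly quasi-isometrically embedded in $Y$.
\end{pro}

\begin{proof}
We first show that a disc $D$ with boundary length $n$ has $O(n)$ squares. Take $\theta=\pi/3$ in every square. By Lemma~\ref{lem:degrees}, interior vertices have $\kappa\leq0$. Equality holds for chambers of degree $3$, panels of degree $4$ and blocks of degree $6$. Call these interior vertices \emph{flat}, and call a square flat if its four vertices are. By~\eqref{eq:GB}, the degrees of the remaining vertices add up to $O(n)$. So there are $O(n)$ nonflat squares. A square shares an edge with at most four others, so it suffices to join every square to a nonflat one by a chain of adjacent squares of bounded length.

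Let $v$ be a block all of whose squares are flat, and suppose that the same holds for the corners of the triangles around $v$. Flat blocks have label $3$. By $(*)$, the six triangles around $v$ have a common type, which is Euclidean. Their six sides at $v$ project to edges of the tiling at the image of $v$, and consecutive ones make an angle $\pi/3$. By Lemma~\ref{lem:degrees}, each of the three mirrors through this point occurs exactly twice. If only three edges occurred, the middle one would occur three times. So at least four consecutive edges occur, and two of them are opposite.

Fix a linear form on the plane which is nonconstant on every mirror. We can pass from $v$, along a side, to another block where the value of the form is larger by a definite amount. We repeat this as long as the assumption above holds. All the triangles that we meet lie in one coset, so the process stops after a bounded number of steps by Lemma~\ref{lem:bounded}(2). We have then found a nonflat square at bounded distance, as required.

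The complex $K$ is simply connected, and we have shown that it satisfies a linear isoperimetric inequality. So its $1$-skeleton is hyperbolic. Panels are finite by Lemma~\ref{lem:bounded}(1), so each edge of $K$ lies in finitely many squares. The isoperimetric inequality then shows that each edge lies in finitely many embedded cycles of each length, that is, the $1$-skeleton is fine. The group $G$ acts on it cocompactly, with trivial edge stabilizers. By Bowditch's definition~\cite{Bow}, $G$ is hyperbolic relative to the infinite block stabilizers. Peripheral subgroups are undistorted, and a group which is hyperbolic relative to hyperbolic groups is hyperbolic (see~\cite[Lemma~5.4 and Corollary~2.41]{Osi}).
\end{proof}

\section{The distortion estimate}\label{sec:caps}

\begin{defi}
An \emph{$n$-cap} is a disc $D$ whose boundary is the union of two paths $\omega$ and $\eta$ of positive length with the same endpoints, such that:
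\begin{itemize}
\item the \emph{base} $\omega$ is an $r$-path, for some reflection $r$;
\item the path $\eta$ has length at most $n$, and none of its inner vertices is a block.
\end{itemize}
\end{defi}

A quantity is \emph{polynomially bounded} if, for all $n$-caps, it is at most a polynomial in $n$ that depends only on $Y$. This section is devoted to the following statement.

\begin{pro}\label{pro:caps}
The sum of the degrees of the blocks on the base of an $n$-cap is polynomially bounded.
\end{pro}

Let $D$ be an $n$-cap, endowed with the $r$-angles. Suppose that $r'$ is parallel to $r$. Then $D_{r'}$ is disjoint from $\omega$. By Lemma~\ref{lem:forest}, every $r'$-path in the interior of $D$ extends to an $r'$-path meeting $\partial D$ exactly in its two endpoints, which are panels of $\eta$. This path cuts $D$ into two discs. The one that does not contain $\omega$ is again an $n$-cap, and we call it a \emph{subcap} of $D$. A subcap is determined by the two endpoints of its base, because $D_{r'}$ is a forest. So \emph{$D$ has at most $n^2$ subcaps}.

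A vertex of $D$ is \emph{regular} if it is not on $\eta$ and has $\kappa=0$. Otherwise it is \emph{singular}. A chamber is \emph{bad} if one of its squares has a nonzero angle at a singular vertex, and \emph{good} otherwise.

\begin{lem}\label{lem:bad}
At most $40n$ squares of $D$ have a bad chamber.
\end{lem}

\begin{proof}
As in the proof of Lemma~\ref{lem:forest}, we have $\kappa\leq0$ outside $\eta$. So~\eqref{eq:GB} gives
$$\sum_{v\notin\eta}|\kappa(v)|+\sum_{v\in\eta}\angle(v)\leq\pi n.$$
All angles are multiples of $\pi/2$, so a singular vertex $v\notin\eta$ has $\angle(v)\leq5|\kappa(v)|$. Hence at most $10n$ squares have a nonzero angle at a singular vertex. These include all the squares at singular chambers, and a regular chamber has degree at most $4$.
\end{proof}

\begin{lem}\label{lem:layer}
Let $q$ be a square at a block $v$ of $\omega$, and assume that its chamber $g$ is good. Then $g$ is a triangle with exactly one thin square, and one of the following holds.
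\begin{enumerate}
\item The square $q$ is thick. Then $v$ is regular, and its only thick squares are the first and the last. One side of $g$ and its two adjacent corners are consecutive vertices of $\omega$. The third corner, called the \emph{apex}, is interior. We say that $g$ is \emph{upright}.
\item The square $q$ is thin. Then the two other corners of $g$ are interior and have label $3$. The side between them, called the \emph{top}, carries a reflection parallel to $r$. We say that $g$ is \emph{inverted}.
\end{enumerate}
In both cases, the sides of $g$ that are not on $\omega$ are interior of degree $4$.
\end{lem}

\begin{proof}
The chamber $g$, its panels and the blocks of its thick squares are regular. This gives the last statement. If $g$ has a thin square, then, having total angle $2\pi$ and degree at least $3$, it has one thin and two thick squares.

Suppose that $q$ is thick. Then $\angle(v)=\pi$. The first and last squares at $v$ are thick, so there is no other thick square. Thus $q$ contains an edge of $\omega$. The panel of this edge is regular, hence has degree $2$, and both its squares contain $g$. An immersed cycle in $\Gamma$ has an edge avoiding any given vertex, so $g$ has a thin square by Lemma~\ref{lem:angles}(1). The apex does not carry $r$, and every block on $\partial D$ does. So the apex is interior.

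Suppose that $q$ is thin. Then $r$ is carried by $v$, but by neither panel of $q$. By Lemma~\ref{lem:parallel}, the top carries a reflection parallel to $r$. So the two other corners do not carry $r$, and they are interior. They are regular, so they have label $3$ by Lemma~\ref{lem:angles}(3).
\end{proof}

An inner block $v$ of $\omega$ is a \emph{peak} if $d(v)>2$ and its two neighbours on $\omega$ project to the same edge of $\Sigma$. A \emph{fold} is a pair of consecutive squares at a block of $\omega$ that both belong to inverted triangles.

\begin{lem}\label{lem:fold}
There is an injection from the set of folds of $D$ to the set of pairs $(D',v')$, where $D'$ is a subcap of $D$ and $v'$ is a peak of $D'$.
\end{lem}

\begin{proof}
Consider a fold at $v$. Its two triangles share a side, hence a second corner $v'$ by $(*)$. They project to equal or adjacent vertices of the polygon of $v$. By Lemma~\ref{lem:angles}(2), these vertices are equal. So the two tops project to the same edge of $\Sigma$.

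The two tops and their adjacent corners form an interior $r'$-path of length $4$ centered at $v'$, with $r'$ parallel to $r$. Extend it to the base of a subcap $D'$. The two triangles lie outside $D'$, since they have $v$ as a corner. So exactly two squares at $v'$ lie outside $D'$. The degree of $v'$ in $D$ is at least $6$, so its degree in $D'$ is at least $4$, and $v'$ is a peak of $D'$. The two squares at $v'$ outside $D'$ determine the fold.
\end{proof}

The next lemma is the key step.

\begin{lem}\label{lem:peaks}
The number of peaks of an $n$-cap is polynomially bounded.
\end{lem}

\begin{proof}
Call a peak \emph{ordinary} if all its squares have good chambers. At most $40n$ peaks are not ordinary. The types of the panels around a block alternate, so a peak has even degree. By Lemma~\ref{lem:layer}, the second and third squares at an ordinary peak $v$ therefore form a fold. Call the associated pair $(D',v')$ the \emph{successor} of $(D,v)$. If $v'$ is ordinary in $D'$, for the angles defined by the base of $D'$, it has a successor in turn.

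We claim that the number of consecutive successors is at most a constant $k_0$. Let $v_0,\dots,v_{k-1}$ be successive ordinary peaks, with $k\geq2$. By $(*)$, the triangles around $v_i$ in the $i$-th cap have a common type. An upright triangle at $v_{i+1}$ shares a side and two corners with an inverted triangle at $v_i$. So all these triangles have the same type $T$, and they lie in one coset of $A_T$. By Lemma~\ref{lem:layer}(2), the two edges of $T$ other than the type of $v_i$ have label $3$. Since $v_0$ and $v_1$ have different types, $T$ is Euclidean.

Project to the tiling, keeping the same names (see Figure~\ref{fig:peak}). The two panels of the base at $v_i$ project to one edge. Write it as $[v_i-e,v_i]$, with $e$ a unit vector. The first triangle at $v_i$ projects to a tile containing this edge, with third vertex $a$. The second triangle projects to a different tile, since its square at $v_i$ is thin. So it projects to the other tile containing $[v_i,a]$, whose third vertex is $a+e$. Hence $v_{i+1}=a+e$, and the panels of the next base at $v_{i+1}$ project to $[v_{i+1}-e,v_{i+1}]$. Thus $e$ does not depend on $i$, and
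$$\langle v_{i+1}-v_i,e\rangle=1/2.$$
Lemma~\ref{lem:bounded}(2) now bounds $k$, which proves the claim.

The successor map on a given cap is injective, and a cap has at most $n^2$ subcaps. By induction on $k$, at most $40n\cdot n^{2k}$ peaks of an $n$-cap have exactly $k$ consecutive successors. Summing over $k\leq k_0$ gives the result.
\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.8]
\draw[gray] (-1.6,0)--(1.3,0) node[right,black]{$r$};
\draw[gray] (-1.6,0.866)--(1.3,0.866) node[right,black]{$r'$};
\draw[fill=black!5] (-1,0)--(0,0)--(-0.5,0.866)--cycle;
\draw[fill=black!15] (0,0)--(0.5,0.866)--(-0.5,0.866)--cycle;
\draw[->,very thick] (-1,0)--(0,0);
\draw[->,very thick] (-0.5,0.866)--(0.5,0.866);
\node[below] at (-1,0) {$v_i-e$};
\node[below] at (0,0) {$v_i$};
\node[above] at (-0.5,0.866) {$a$};
\node[above] at (0.5,0.866) {$v_{i+1}$};
\end{tikzpicture}
\caption{The projections of a peak and of its successor.}
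\label{fig:peak}
\end{figure}

\begin{lem}\label{lem:apex}
The degrees of the blocks of $\omega$, and the degrees of the apexes of upright triangles, are polynomially bounded.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:fold} and~\ref{lem:peaks}, the number of folds is polynomially bounded. At a block of $\omega$, all but at most $40n+2$ squares belong to inverted triangles, and any two consecutive such squares form a fold. This proves the first statement.

Let $a$ be an apex. By Lemma~\ref{lem:parallel}, it carries a reflection $r'$ parallel to $r$. At least two edges of $D_{r'}$ contain $a$. Extend each of them to an $r'$-path, stopping when it first reaches $\partial D$. These paths meet only at $a$, so they cut $D$ into at most $n$ discs. One of these contains $\omega$, and the others are subcaps with $a$ on their base. Let $j$ be the degree of $a$ in the disc containing $\omega$. By the first statement applied to the subcaps, $d(a)-j$ is polynomially bounded.

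The $j$ chambers around $a$ in that disc define an immersed path in the block $a$, of length at least $j-1$ and without $r'$-edges. Going around $a$ the other way joins its endpoints by a path of length at most $N(d(a)-j+1)$ in the same block. By Lemma~\ref{lem:dihedral}(2), we have $j-1\leq\mu N(d(a)-j+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:caps}]
By Lemma~\ref{lem:apex}, it remains to bound the number of blocks of $\omega$. Let $\gamma$ be a subpath of $\omega$ whose endpoints are blocks. Its \emph{width} is the number of distinct polygons to which its blocks project. For $0\leq w\leq\infty$, let $L_w(n)$ be the supremum of the number of blocks of such a path of width at most $w$, over all $n$-caps, with $L_0(n)=0$. We will find a constant $w_0$ and a polynomial $P$ such that, for all $w\geq1$,
\begin{equation}\label{eq:rec}
L_w(n)\leq P(n)\left(1+L_{\min(w,w_0)-1}(n)\right).
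\end{equation}
Applying this $w_0$ times bounds $L_\infty(n)$ by a polynomial.

Let $\gamma$ have width at most $w$. Cut it at the peaks, and at the blocks having a square with a bad chamber. By Lemmas~\ref{lem:bad} and~\ref{lem:peaks}, the number of pieces is polynomially bounded. Consider a piece with blocks $v_0,\dots,v_{k+1}$, where $k\geq1$. By Lemma~\ref{lem:layer}, the chambers around $v_1,\dots,v_k$ form a sequence of triangles, in which consecutive triangles share an interior side of degree $4$. Exactly $k+1$ of them are upright, one for each panel of the piece. By $(*)$, they all have the same type $T$, and consecutive upright triangles have the same apex. So if no triangle is inverted, $k+1$ is at most the degree of an apex, which is polynomially bounded.

Suppose that there is an inverted triangle at some $v_i$. Then $d(v_i)>2$ and $v_i$ is not a peak. So the neighbours of $v_i$ on $\omega$ project to opposite edges of its polygon. If $m$ is the label of $v_i$, the chambers around $v_i$ must cover the $m$ vertices on one side of these two edges. By Lemma~\ref{lem:angles}(2), there are at least $m-1$ thick squares at $v_i$. There are only two, so $m=3$. Together with Lemma~\ref{lem:layer}(2), this shows that $T$ is Euclidean.

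In the tiling, the blocks of the piece project onto $w'$ consecutive vertices of the mirror of $r$. We have $w'\leq\min(w,w_0)$, for a constant $w_0$ given by Lemma~\ref{lem:bounded}(2). The sides shared by consecutive triangles do not carry $r$. So all the triangles project into one strip, between the mirror of $r$ and the mirror of a parallel reflection $r'$.

Taken in order, the tops of the inverted triangles and their adjacent corners form an interior path $\gamma'$ in $D_{r'}$. It contains the apex of every upright triangle of the sequence. This path does not backtrack. Indeed, at a block between two consecutive tops, the intervening triangles contribute only two thick squares, whereas a full turn contains at least four. Thus $\gamma'$ lies in the base of a subcap.

We saw that the piece goes straight through every block at which there is an inverted triangle. Such a block does not project to one of the two extreme vertices. Hence each block of $\gamma'$ projects to the tip of one of the $w'-1$ tiles of the strip that have an edge in the projection of the piece. So $\gamma'$ has width at most $w'-1$. It follows that $k+1$ is at most $L_{w'-1}(n)$ times the largest degree of an apex. By Lemma~\ref{lem:apex}, this proves~\eqref{eq:rec}.
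\end{proof}

\section{The hierarchy}\label{sec:hierarchy}

\begin{pro}\label{pro:qc}
The stabilizer of a wall of $Y$ is quasiconvex in $G$.
\end{pro}

\begin{proof}
The panels containing the edges dual to the wall lie in one component $\mathcal T$ of some forest $K_r$. We may assume that $\mathcal T$ contains a block, since otherwise the stabilizer is trivial. Let $Q$ be the connected subgraph of $Y$ which is the union of the blocks of $\mathcal T$, and let $H$ be the stabilizer of $\mathcal T$ in $G$.

Each panel lies in exactly one such tree, and in finitely many blocks. So $H$ acts cocompactly on $\mathcal T$. The stabilizer of a block of $\mathcal T$ has trivial image in $W$, so it preserves $K_r$ and is contained in $H$. Hence $H$ acts cocompactly on $Q$. Moreover $H$ is free, since it acts on $\mathcal T$ with free vertex stabilizers and trivial edge stabilizers. The stabilizer of the wall acts cocompactly on the wall. It is thus a finitely generated subgroup of $H$, and so it is quasiconvex in $H$. It remains to show that $Q$ is quasiconvex in $Y$.

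\medskip

We claim that two vertices $x,y\in Q$ at distance $n$ in $Y$ are at distance polynomially bounded in $n$ in $Q$. After cutting a geodesic between them, we may assume that none of its edges and inner vertices lies in $Q$. This geodesic gives a path of length $2n$ in $K$, through chambers and panels. Adding at most two edges at each end, we obtain a path between vertices $b$ and $b'$ of $\mathcal T$ containing $x$ and $y$ respectively. Its inner vertices are chambers, and panels outside $\mathcal T$. Each of its panels meets the geodesic.

If $b=b'$, the claim follows from Proposition~\ref{pro:hyp}. Otherwise, erase loops to obtain an embedded path $\eta$, and let $\omega$ be the geodesic from $b$ to $b'$ in $\mathcal T$. The embedded cycle $\omega\cup\eta$ bounds a $(2n+4)$-cap. List in order the squares at the blocks of $\omega$. Their chambers lie in $Q$, and two consecutive ones lie in a common panel contained in $Q$. By Proposition~\ref{pro:caps} and Lemma~\ref{lem:bounded}(1), the first chamber $x'\in b$ and the last chamber $y'\in b'$ are at polynomially bounded distance in $Q$. The chambers $x'$ and $y'$ lie in panels of $\eta$, so $d_Y(x,x')$ and $d_Y(y,y')$ are at most $n+N$. By Proposition~\ref{pro:hyp}, $d_Q(x,x')$ and $d_Q(y,y')$ are $O(n)$. This proves the claim.

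\medskip

In a hyperbolic group, polynomial distortion implies quasiconvexity (see~\cite{Kap}). We recall the argument. Assume that geodesic triangles in $Y$ are $\delta$-slim. By the claim and~\cite[Proposition~III.H.1.6]{BH}, a geodesic of length $n$ with endpoints in $Q$ stays within $O(\log(n+2))$ of $Q$. Let $z$ be a point of this geodesic at maximal distance $R$ from $Q$, and assume that $R>2\delta$. Move a distance $2R$ from $z$ in each direction, stopping at an endpoint if necessary, and join the two resulting points to nearest points $z_1,z_2\in Q$. The two joining segments stay at distance at least $R$ from $z$. So $z$ is within $2\delta$ of a geodesic $[z_1,z_2]$, which has length at most $6R$. Hence $R\leq2\delta+O(\log(6R+2))$, and $R$ is uniformly bounded.
\end{proof}

We use Wise's quasiconvex hierarchy theorem in the following form.

\begin{thm}[{\cite[Theorem~13.3]{Wis}, see also~\cite[Section~2]{Ago}}]\label{thm:wise}
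Let a hyperbolic group be the fundamental group of a finite graph of groups, with quasiconvex edge groups and with hyperbolic, virtually compact special vertex groups. Then it is virtually compact special.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:union} and Proposition~\ref{pro:hyp}, it suffices to show that $G_Y$ is virtually compact special for every bounded region $Y$. We use induction on the cardinality of the box. If $Y$ has no edge, then $G_Y$ is trivial.

Otherwise, some edge of $Y$ goes from $h_c=k$ to $h_c=k+1$. Cut $Y$ at this level, as in the proof of Proposition~\ref{pro:walls}. Since $G_Y$ preserves $h$, it acts on the dual tree without inversion, and this action is cocompact. The edge stabilizers are stabilizers of walls of $Y$, so they are quasiconvex by Proposition~\ref{pro:qc}. The vertex stabilizers are the groups $G_{Y'}$, for regions $Y'\subset Y$ with smaller boxes. They are hyperbolic, and virtually compact special by induction. Theorem~\ref{thm:wise} concludes the proof.
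\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

The following permanence properties are well known.

\begin{lem}\label{lem:perm}
Among countable groups, the Haagerup property and weak amenability with constant $1$ pass to subgroups and to increasing unions. They also pass from a normal subgroup $H$ to the whole group $G$ if $G/H$ is amenable.
\end{lem}

\begin{proof}
Restriction to a subgroup and extension by zero preserve positive definiteness, and do not increase the Herz--Schur norm. This gives the first statement.

For the second, choose a set-theoretic section $\sigma:G/H\to G$, and put $a(g,y)=\sigma(y)^{-1}g\,\sigma(g^{-1}y)\in H$. Given a function $\varphi$ on $H$ and a finite set $F\subset G/H$, there is a function $\varphi_F$ on $G$ such that
$$\varphi_F(k^{-1}g)=\frac1{|F|}\sum_{y\in gF\cap kF}\varphi\big(a(k,y)^{-1}a(g,y)\big),$$
because $a(k,y)^{-1}a(g,y)=a(k^{-1}g,k^{-1}y)$. This formula shows that $\varphi\mapsto\varphi_F$ preserves positive definiteness and does not increase the Herz--Schur norm. It also preserves finiteness of the support and vanishing at infinity. Choosing first a F\o lner set $F$, and then $\varphi$ close to $1$ on a large finite set, makes $\varphi_F$ close to $1$ on any given finite subset of $G$.
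\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A compact special group acts properly and cocompactly on a finite-dimensional CAT(0) cube complex. So it has the Haagerup property (see~\cite{NR}), and it is weakly amenable with constant $1$ (see~\cite{GH}). By Theorem~\ref{thm:main} and Lemma~\ref{lem:perm}, both properties pass to the groups $G_{Y_k}$, then to $A_0$, and then to $A$. The reformulation with median spaces is proved in~\cite{CDH}. The third item follows from the Haagerup property by~\cite{Tu} and~\cite{HK}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:braid}]
Both the Artin group of a Euclidean triangle and $B_4/Z(B_4)$ have finite index in the mapping class group of the five-punctured sphere (see~\cite{CC}). The group $B_4/Z(B_4)$ also has index $2$ in $\mathrm{Aut}(F_2)$ (see~\cite{DFG}). Finally, the commutator subgroup of $B_4$ meets the center trivially, so it embeds in $B_4/Z(B_4)$. The result follows from Corollary~\ref{cor:main} and Lemma~\ref{lem:perm}.
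\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).
\bibitem{AS} K.~Appel and P.~Schupp, \emph{Artin groups and infinite Coxeter groups}, Invent. Math. 72 (1983).
\bibitem{BCGO} M.~Blufstein, V.~Chepoi, H.~Gui and D.~Osajda, \emph{Fit systolic groups, exactly}, arXiv:2602.16472.
\bibitem{Bow} B.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).
\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CC} R.~Charney and J.~Crisp, \emph{Automorphism groups of some affine and finite type Artin groups}, Math. Res. Lett. 12 (2005).
\bibitem{CD} R.~Charney and M.~Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. 8 (1995).
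\bibitem{CDH} I.~Chatterji, C.~Dru\c tu and F.~Haglund, \emph{Kazhdan and Haagerup properties from the median viewpoint}, Adv. Math. 225 (2010).
\bibitem{CCJJV} P.-A.~Cherix, M.~Cowling, P.~Jolissaint, P.~Julg and A.~Valette, \emph{Groups with the Haagerup property}, Birkh\"auser, 2001.
\bibitem{DFG} J.~Dyer, E.~Formanek and E.~Grossman, \emph{On the linearity of automorphism groups of free groups}, Arch. Math. 38 (1982).
\bibitem{GH} E.~Guentner and N.~Higson, \emph{Weak amenability of CAT(0)-cubical groups}, Geom. Dedicata 148 (2010).
\bibitem{Hae1} T.~Haettel, \emph{Virtually cocompactly cubulated Artin--Tits groups}, arXiv:1509.08711.
\bibitem{Hae2} T.~Haettel, \emph{Cubulation of some triangle-free Artin groups}, arXiv:2003.09031.
\bibitem{HMS} M.~Hagen, A.~Martin and A.~Sisto, \emph{Extra-large type Artin groups are hierarchically hyperbolic}, arXiv:2109.04387.
\bibitem{HW} F.~Haglund and D.~Wise, \emph{Coxeter groups are virtually special}, Adv. Math. 224 (2010).
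\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).
\bibitem{HJP} J.~Huang, K.~Jankiewicz and P.~Przytycki, \emph{Cocompactly cubulated 2-dimensional Artin groups}, Comment. Math. Helv. 91 (2016).
\bibitem{HO} J.~Huang and D.~Osajda, \emph{Large-type Artin groups are systolic}, arXiv:1706.05473.
\bibitem{Hum} J.~Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge Univ. Press, 1990.
\bibitem{Jan} K.~Jankiewicz, \emph{Residual finiteness of certain 2-dimensional Artin groups}, arXiv:2006.04717.
\bibitem{Kap} I.~Kapovich, \emph{The combination theorem and quasiconvexity}, Internat. J. Algebra Comput. 11 (2001).
\bibitem{vdL} H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.
\bibitem{NR} G.~Niblo and L.~Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol. 1 (1997).
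\bibitem{Ope} OpenAI, \emph{An Artin group with no geometric CAT(0) action}, preprint, 2026, github.com/openai/math.
\bibitem{Osi} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Tit} J.~Tits, \emph{Normalisateurs de tores I. Groupes de Coxeter \'etendus}, J. Algebra 4 (1966).
\bibitem{Tu} J.-L.~Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999).
\bibitem{Wis} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.
\bibitem{WY} X.~Wu and S.~Ye, \emph{Pure braid groups are RFRS but not virtually special}, arXiv:2608.13978.
\end{thebibliography}

\end{document}
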